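\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{fact}{Fact}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Circle Maps Near the Critical Line:\\ A Universal Exponent for the Onset of Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study families of circle maps which lose invertibility through a cubic critical point, as $x+t-\frac{K}{2\pi}\sin 2\pi x$ does at $K=1$. For $K<1$ the measure of the quasiperiodic parameters $t$ is comparable to $(1-K)^\beta$. For $K>1$ the measure of the chaotic parameters, in either the topological or the ergodic sense, is comparable to $(K-1)^\beta$. The exponent is the same on both sides and for all families. The first law was found numerically by Jensen, Bak and Bohr.

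AMS subject codes: 37E10, 37E20, 37E45
\end{abstract}

\section{Preliminaries}
\subsection{Introduction}

In a family of circle diffeomorphisms, irrational rotation numbers occur with positive probability (Herman \cite{H1}). In a family of critical homeomorphisms they occur with probability zero (\'Swi\c{a}tek \cite{S}), and even on a set of dimension less than one (Graczyk and \'Swi\c{a}tek \cite{GS}). Once invertibility is lost, chaos appears. This paper determines the rates at which quasiperiodicity disappears and chaos sets in.

\paragraph{Hypotheses.}
{\em Let $F_\eps(x)$ be $C^\infty$ in $(x,\eps)$, with $F_\eps(x+1)=F_\eps(x)+1$. Assume that
\begin{itemize}
\item $DF_0>0$ off $\Z$, while $DF_0(0)=0$ and $D^3F_0(0)>0$;
\item $\partial_\eps DF_\eps(0)<0$ at $\eps=0$.
\end{itemize}
We consider the circle maps $F_\eps+t$. The parameter $t$ ranges over a compact interval $T$ on which the rotation number $\rho(F_0+t)$ is not constant.}

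\medskip
For the Arnold family in the abstract, $\eps=K-1$. Call a map {\em locked} if there is a rational $p/q$ such that every orbit converges to a cycle of period $q$ and rotation number $p/q$.

\paragraph{Theorem A.}
{\em There is a universal number $\beta\in(0,\infty)$ with the following property. For every family as above there is $C$ such that, for all small $\eps<0$,
\[ C^{-1}|\eps|^\beta\le\bigl|\{t\in T:\rho(F_\eps+t)\notin\mathbb Q\}\bigr|\le C|\eps|^\beta .\]}

\paragraph{Theorem B.}
{\em For the same $\beta$ and all small $\eps>0$, each of the following properties of $F_\eps+t$ defines a set of $t\in T$ of measure between $C^{-1}\eps^\beta$ and $C\eps^\beta$:
\begin{enumerate}
\item the map is not locked;
\item its topological entropy is positive;
\item its rotation interval is not a point;
\item it has an absolutely continuous ergodic invariant probability with positive Lyapunov exponent.
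\end{enumerate}}

\paragraph{Relation to earlier work.}
Jensen, Bak and Bohr \cite{JBB} observed the law of Theorem A numerically, with $\beta\approx0.34$; see \cite{EFU} for further experiments. To our knowledge, neither the existence nor the universality of the exponent had been proved. MacKay and Tresser \cite{MT} described the topological structure of the transition to chaos. Yampolsky \cite{Ya} proved hyperbolicity of renormalization on the critical line. The closest work off that line is by Goncharuk and Yampolsky \cite{GY}, who exhibit a second unstable direction and deduce smoothness of individual irrational tongues. A statement about measure requires estimates which can be summed over all rotation numbers, including those near saddle-node bifurcations. We do not compute $\beta$, and we do not claim that the measures divided by $|\eps|^\beta$ converge.

\paragraph{The method and its sources.}
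At distances much larger than $s=\sqrt{|\eps|}$ from the origin, $F_\eps$ looks critical. We cut the parameter line into windows on which the closest returns first reach the scale $s$. Outside these windows the map is locked. A definite part of each window is quasiperiodic if $\eps<0$, and chaotic if $\eps>0$. The total length of the windows is almost multiplicative in $s$, and therefore obeys a power law.

Several ideas are borrowed. The expression of parameter derivatives through reciprocal lengths of intervals is from \cite{GS}. Shadowing smooth renormalizations by analytic ones is the strategy of \cite{GM,GMM}; we need a version which is uniform and tolerates a defect at scale $s$. Funnel asymptotics like those of Section 3.3 appear in \cite{KT}. The Lipschitz argument of Section 4.3 is Herman's \cite{H1}. Rescaling to the quadratic family is familiar from homoclinic bifurcations \cite{PT}.

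\subsection{Topological description}

We work with lifts, and write $\phi_t=\phi+t$ for any map $\phi$.

\paragraph{Words and returns.}
A {\em word} $w=(k_1,\dots,k_n)$ of positive integers has length $|w|=n$ and convergents $p_l/q_l=[k_1,\dots,k_l]$, with $p_0/q_0=0/1$. Its {\em cylinder} is the open interval between $p_n/q_n$ and $(p_n+p_{n-1})/(q_n+q_{n-1})$. We write $w1^j$ for $w$ followed by $j$ ones, and put
\[ \phi^{[l]}=\phi^{q_l}-p_l .\]
Let $\phi$ be continuous and non-decreasing, with $\rho(\phi)$ in the cylinder of $w$. Then $\phi^{[n]}(x)$ and $\phi^{[n-1]}(x)$ lie on opposite sides of $x$, and every orbit meets the interval between them (mod $1$) within $q_n$ steps. The return map is $\phi^{[n]}$ between $x$ and $\phi^{[n-1]}(x)$, and $\phi^{[n-1]}$ on the other part. When orientation matters we describe the case of odd $n$, where $\phi^{[n]}(x)<x$.

\paragraph{Non-invertible maps.}
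Put $f^+(x)=\max_{y\le x}f(y)$ and $f^-(x)=\min_{y\ge x}f(y)$. The rotation interval of $f$ is $[\rho(f^-),\rho(f^+)]$. If it is not a point, the entropy is positive \cite{ALM}. A locked map has zero entropy and fails property 4. So Theorem B requires only an upper bound for property 1 and lower bounds for properties 3 and 4.

\subsection{Notations}

\paragraph{A class of critical maps.}
For $\Lambda>1$ and $s\ge0$, let $\CC(\Lambda,s)$ consist of the $C^\infty$ degree one maps $g$ which satisfy, for $0<|x|\le1/2$,
\begin{gather}
x^2/\Lambda\le Dg\le\Lambda x^2,\qquad |D^3g|\le\Lambda,\qquad Sg\le\Lambda-1/(\Lambda x^2),\label{c1}\\
|g(x)-g(0)-\kappa x^3|\le\Lambda|x|^3\omega(x),\qquad |x^2Sg(x)+4|\le\Lambda\omega(x).\label{c2}
\end{gather}
Here $S$ is the Schwarzian derivative, $\kappa\in[1/\Lambda,\Lambda]$ is a constant, and $\omega(x)=|x|+s/|x|$. Since $S(x^3)=-4/x^2$, condition (\ref{c2}) says that $g$ is almost a pure cube for $s\ll|x|\ll1$.

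\paragraph{Uniform constants.}
The letters $C,c>0$ and $\lambda,\theta\in(0,1)$ denote constants which may change from line to line. They depend only on $\Lambda$, or on the family $F_\eps$ when one is given. The same holds for the constants implicit in $O(\cdot)$ and $\asymp$. In particular, none depends on $s$, $t$ or the word.

\paragraph{Commuting pairs.}
Let $g\in\CC(\Lambda,s)$ have irrational rotation number $[k_1,k_2,\dots]$. Let $I_n$ be the interval between $0$ and $g^{[n]}(0)$, and let $\ell_n=|I_n|$. The pair $\zeta_n(g)=(\eta,\xi)$ consists of $\eta=g^{[n]}|I_{n-1}$ and $\xi=g^{[n-1]}|I_n$, rescaled linearly so that $\eta(0)=-1$. Its period is $k_{n+1}$, and its renormalization is $\RR\zeta_n=\zeta_{n+1}$.

Following \cite{GMM}, a normalized critical commuting pair of period $k$ is {\em $K$-controlled} if $\xi(0)$ and the $C^3$ norms of $\eta,\xi$ are at most $K$, and all the numbers
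\[ \xi(0)-\eta\xi(0),\quad \eta^{k-1}\xi(0)-\eta^k\xi(0),\quad \eta^k\xi(0),\quad -\eta^{k+1}\xi(0),\quad \min_{[\eta^k\xi(0),\xi(0)]}D\eta \]
are at least $1/K$. We use the $C^2$ distance $d$ of \cite{GMM}. On controlled pairs it is comparable to $|\xi(0)-\tilde\xi(0)|$ plus the $C^2$ distance of the branches on their common domains.

\subsection{Prerequisites}

\begin{fact}[Bounded geometry \cite{S,H2,FM}]\label{geo}
Let $g\in\CC(\Lambda,s)$ have irrational rotation number, and let $n\ge1$. Let $Y_n$ be the interval between $(g^{[n-1]})^{-1}(0)$ and $g^{[n]}g^{[n-1]}(0)$. It contains $0$ and $g^{[n]}(I_{n-1})$.

{\rm(a)} We have $\ell_0\asymp1$, $\ell_{n-1}\asymp\ell_n\asymp|Y_n|$ and $\ell_{n+j}\le C\lambda^j\ell_n$.

{\rm(b)} Let $B$ be the $c_0\ell_n$-neighborhood of $Y_n$, for a small uniform $c_0$. For $1\le i\le q_n$ put $G_i=g^{q_n-i}-p_n$, $B_i=G_i^{-1}(B)$ and $r_i=\dist(B_i,\Z)$. Then $|B_1|\asymp\ell_n^3$, and on $B_i$
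\[ DG_i\asymp\ell_n/|B_i|,\qquad |D\log DG_i|\le C/|B_i| .\]
For $i<q_n$ we have $r_i\ge c\max(\ell_n,|B_i|)$. For every $r>0$,
\begin{equation}\label{sq}
\sum_{i:\ r\le r_i<2r}|B_i|^2\le Cr^2(\ell_n/r)^\theta .
\end{equation}

{\rm(c)} The pairs $\zeta_n(g)$ are uniformly controlled. For $n\ge n_0(\Lambda)\ge2$ they have negative Schwarzian and obey Yoccoz's estimate: if $k=k_{n+1}$, $x\in[-1,0]$ and $x_j=\eta^j\xi(x)$, then
\[ x_j-x_{j+1}\asymp\min(j+1,k-j)^{-2},\qquad 0\le j<k .\]
\end{fact}

These estimates are usually stated for a single map. Their proofs use only cross-ratio distortion, the Koebe principle and the bounds (\ref{c1}), so the constants depend only on $\Lambda$. For the form given in (b), note that the critical values of $G_1$ nearest to $0$ are $g^{[n-1]}(0)$ and $g^{[n]}(g^{[n-1]})^{-1}(0)$. Both lie at distance $\asymp\ell_n$ from $Y_n$, which provides the Koebe space. The $B_i$ have bounded overlap, and $|B_i|\le C\lambda^{n-m}\ell_m$ when $r_i\asymp\ell_m$. This gives (\ref{sq}).

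\begin{fact}[Convergence \cite{FM,KY}; this form is in {\cite[Section 2]{GMM}}]\label{conv}
Let $\mathcal K$ be a $C^\omega$-compact set of analytic critical commuting pairs of cubic type. There is $C$ such that $d(\RR^j\zeta,\RR^j\tilde\zeta)\le C\lambda^j$ whenever $\zeta,\tilde\zeta\in\mathcal K$ have the same irrational rotation number.
\end{fact}

Applied to the pairs $(F-1,F)$, this gives $d(\zeta_j(F),\zeta_j(\tilde F))\le C\lambda^j$ on compact sets of analytic cubic critical circle maps.

\begin{fact}[The Key Lemma of \cite{GMM}]\label{key}
For every $K$ there are $\delta_0$ and $L$ with the following property. If two $K$-controlled pairs have negative Schwarzian, the same irrational rotation number, and distance $d(\zeta,\tilde\zeta)<\delta_0$, then $d(\RR\zeta,\RR\tilde\zeta)\le L\,d(\zeta,\tilde\zeta)$.
\end{fact}

\begin{fact}[Herman and Yoccoz \cite{Yo}; see \cite{Ben} for the constants]\label{HY}
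Let $F$ be a smooth circle diffeomorphism with $\|DF\|_{C^2}\le K$, $DF\ge1/K$, and $|\rho(F)-p/q|\ge K^{-1}q^{-5/2}$ for all $p/q$. Then $F$ is conjugate to a rotation by a map whose bi-Lipschitz constant depends only on $K$.
\end{fact}

\begin{fact}[Jakobson \cite{J}, in the uniform form of Berger \cite{Ber}]\label{jak}
There are $b_0,b_1>0$ such that, if $\|E\|_{C^2([-3,3]^2)}\le b_0$, then the map $X\mapsto X^2+a+E(X,a)$ has an absolutely continuous ergodic invariant probability with positive Lyapunov exponent for a set of $a\in[-2,0]$ of measure at least $b_1$.
\end{fact}

This is the main theorem of \cite{Ber} for perturbations of the form $(E(X,a),0)$.

\subsection{Three propositions}

\paragraph{Replacing $F_\eps$ by a critical map.}
Conjugate by a small translation so that $f=F_\eps$ has its inflection point at $0$. Then
\begin{equation}\label{nf}
f(x)=f(0)+\kappa s^3\Pi(x/s)+r(x),\qquad \Pi(y)=y^3-3\,\mathrm{sign}(\eps)\,y,
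\end{equation}
where $\kappa\asymp1$, $s\asymp|\eps|^{1/2}$, and $D^jr=O(|x|^{4-j})$ for $j\le3$. If $\eps>0$, then $f$ has turning points $c_\pm=\pm s+O(s^2)$, and there are points $e_\pm=\pm2s+O(s^2)$ with $f(e_\pm)=f(c_\mp)$. The map $f^-$ is constant on $[e_-,c_+]$, the map $f^+$ is constant on $[c_-,e_+]$, and elsewhere (mod $1$) they agree with $f$.

\begin{prop}\label{mod}
There are $\Lambda$ and $R$ such that for each small $\eps\ne0$ some $g\in\CC(\Lambda,s)$ agrees with $f$ off $U+\Z$, where $U=[-Rs,Rs]$, and satisfies $g(U)=f(U)$.

For $\eps>0$ and a given $\gamma\in(0,1)$, we can moreover take $R=3$, $f^-\le g\le f^+$, and $g=f$ off $(e_-,(1+\gamma)s)+\Z$. Then $\Lambda$ and the allowed size of $\eps$ depend on $\gamma$.
\end{prop}

\paragraph{Moving the parameter.}
In the setting of Fact \ref{geo}, put
\[ \Sigma_n=\sum_{i=1}^{q_n}\frac1{|B_i|},\qquad A=g^{-1}(B_1).\]
The interval $A$ has length $\asymp\ell_n$ and contains a $c\ell_n$-neighborhood of $I_{n-1}$.

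\begin{prop}\label{move}
Let $x\in A$ and $\tau\in\R$, and suppose that $g_\tau^{[n]}(x)\in B$. Then $|\tau|\Sigma_n\le C$ and
\[ |g_\tau^{[n]}(x)-g^{[n]}(x)|\asymp|\tau|\ell_n\Sigma_n .\]
Moreover, $g^i_\tau(x)\in B_i$ and $Dg_\tau^{q_n-i}(g_\tau^i(x))\asymp\ell_n/|B_i|$ for $1\le i\le q_n$.
\end{prop}

By continuity in $\tau$, the hypothesis holds on a $c\ell_n$-neighborhood of $I_{n-1}$ whenever $|\tau|\le c/\Sigma_n$.

\paragraph{Windows.}
For $g\in\CC(\Lambda,s)$, the {\em window} $W(w)$ is the interval of those $t$ for which $\rho(g_t)$ lies in the cylinder of $w$. Call $t$ {\em irrational} if $\rho(g_t)$ is. With $n=|w|$, let $\ell(w)$ be the supremum of $\ell_{n-1}+\ell_n$ over irrational $t\in W(w)$. It does not increase when $w$ is extended.

\begin{prop}\label{win}
Compute $\ell_n$ and $\Sigma_n$ at any irrational $t_0\in W(w)$, where $n=|w|$.

{\rm(a)} We have $\ell(w)\asymp\ell_n$, and $|g_t^{[n]}(0)|\le C\ell(w)$ for all $t\in W(w)$. Hence $\ell(wk)\asymp\ell(w)$ for every digit $k$, and $\ell(wv)\le C\lambda^{|v|}\ell(w)$.

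{\rm(b)} If $n\ge2$, then $|W(w)|\asymp1/\Sigma_n$. Also $|W(wk)|\asymp|W(w)|$ for $k=1,2$, and $|W(wv)|\le C\lambda^{|v|}|W(w)|$.
\end{prop}

\section{Proofs of Propositions}

\subsection{Proof of Proposition \ref{mod}}

We look for a smooth $\Gamma$ which equals $\Pi$ off $[-R,R]$, has the form $a_0+a_1y^3$ near $0$, and satisfies $D\Gamma>0$ and $S\Gamma<0$ for $y\ne0$. Given $\Gamma$, define $g$ by putting it in place of $\Pi$ in (\ref{nf}). Near $0$ we have $x^2Sg(x)=y^2S\Gamma(y)+O(|x|)$ with $y=x/s$. Since $y^2S\Gamma\le-c$, and $y^2S\Gamma+4=O(y^{-2})$, conditions (\ref{c1}) and (\ref{c2}) follow.

For $\eps<0$ take $\Gamma=y^3+3y\chi(y/R)$, where $\chi=0$ on $[-\frac12,\frac12]$, $\chi=1$ off $[-1,1]$, and $R$ is large.

For $\eps>0$ put $y_1=1+\gamma/2$, and choose
\[ -2<y_0<y_0'<-1,\quad 1<y_1'<y_1,\qquad \Pi(y_0')=\Pi(y_1),\quad \Pi(y_1')=\Pi(y_0).\]
The condition $S\Gamma<0$ means that $v=(D\Gamma)^{-1/2}$ has $v''>0$. Extend $(D\Pi)^{-1/2}$ from the complement of $(y_0',y_1')$ to a positive function $v_0$ with $v_0''>0$ off $0$, equal to a multiple of $1/|y|$ near $0$. Let $v_1$ be smooth and convex on each side of $0$, equal to $1/|y|$ near $0$, positive on $(y_0,y_1)$, and zero outside. As $a$ grows from $0$ to $\infty$, the integral $\int_{y_0}^{y_1}(v_0+av_1)^{-2}$ decreases to $0$ from a value above $\Pi(y_0')-\Pi(y_0)$. So for some $a$ it equals $\Pi(y_1)-\Pi(y_0)$. Then $D\Gamma=(v_0+av_1)^{-2}$ defines a map $\Gamma$ which equals $\Pi$ off $[y_0,y_1]$.

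On $[y_1',y_1]$ we have $D\Gamma\le D\Pi$, and on $[y_0,y_1]$ we have $\Gamma\ge\Pi(y_1')$. Hence $g\ge f$ on $[c_+,y_1s]$. On $[e_-,c_+]$, monotonicity gives $g\ge f(e_-)$. Thus $g\ge f^-$, and symmetrically $g\le f^+$. \qed

\subsection{Proof of Proposition \ref{move}}

Put $\Phi_i(y)=G_i(G_i^{-1}(y)+\tau)$, $y_0=g^{[n]}(x)$ and $y_i=G_i(g_\tau^i(x))$. Then $y_i=\Phi_i(y_{i-1})$. The sequence $y_i$ is monotone and both its ends lie in $B$, so all of it does. Thus $g^i_\tau(x)\in B_i$ and $|y_i-y_{i-1}|\asymp|\tau|\ell_n/|B_i|$. Summing gives the first two claims. Finally,
\[ g_\tau^{q_n-i}-p_n=\Phi_{q_n}\circ\dots\circ\Phi_{i+1}\circ G_i,\]
and the bounds $|\log D\Phi_j(y_{j-1})|\le C|\tau|/|B_j|$ have a bounded sum. \qed

\subsection{Proof of Proposition \ref{win}}

\paragraph{The parameter derivative.}
Assume $t_0=0$. On $I_{n-1}$ put
\[ u_n=\partial_tg_t^{[n]}\big|_{t=0}=\sum_{i=1}^{q_n}DG_i\circ g^i .\]
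Since $Dg^i\le C|B_i|/\ell_n$ there, Fact \ref{geo}(b) gives
\begin{equation}\label{un}
u_n\asymp\ell_n\Sigma_n,\qquad |D\log u_n|\le C/\ell_n .
\end{equation}
Let $\eta=g^{[n]}$, $\xi=g^{[n-1]}$, $k=k_{n+1}$, $x\in I_n$ and $x_j=\eta^j\xi(x)$. The chain rule gives
\begin{equation}\label{rec}
u_{n+1}(x)=D\eta^k(x_0)\,u_{n-1}(x)+\sum_{j=0}^{k-1}D\eta^{k-1-j}(x_{j+1})\,u_n(x_j).
\end{equation}
The last term shows that $\min u_n$ is non-decreasing in $n$. So $\Sigma_{n+j}\ge c\lambda^{-j}\Sigma_n$. If $k\le2$, the coefficients in (\ref{rec}) are bounded and $\Sigma_{n+1}\asymp\Sigma_n$. It therefore remains to prove (a) and $|W(w)|\asymp1/\Sigma_n$.

\paragraph{Upper bounds.}
Let $t\in W(w)$. If $t\ge0$, then $\eta(0)\le g_t^{[n]}(0)<0$. If $t<0$, then $\xi(g_t^{[n]}(0))\ge g_t^{[n-1]}g_t^{[n]}(0)>0$, so $\xi^{-1}(0)<g_t^{[n]}(0)\le\eta(0)$. In both cases $g_t^{[n]}(0)\in Y_n$. Since $t_0$ was arbitrary, this proves (a). Proposition \ref{move} gives $|t|\le C/\Sigma_n$.

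\paragraph{The lower bound.}
The number $|\eta^2\xi(0)|$ is at least $\ell_{n+1}$ if $k\ge2$, and at least $\ell_{n+2}$ if $k=1$. By Proposition \ref{move} at levels $n$ and $n-1$, the sign of $\eta^2\xi(0)$ persists for $|t|\le c/\Sigma_n$. So for these $t$ the rotation number does not cross $(2p_n+p_{n-1})/(2q_n+q_{n-1})$, which lies inside the cylinder. The half of this interval on which $\rho(g_t)$ moves toward that rational is contained in $W(w)$. \qed

\section{Scaling rules}

\subsection{The main result}

Let $\mathcal W(\delta)$ be the set of words $w$ with $\ell(w)\le\delta$ which have no proper prefix with this property. Their windows are disjoint. Denote the union of these windows by $E(\delta)$. For small $\delta$, every $w\in\mathcal W(\delta)$ is long and has $\ell(w)\asymp\delta$. Appending a bounded number of ones to each word, we obtain from Proposition \ref{win}
\begin{equation}\label{dbl}
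|E(\delta/2)\cap W(u)|\ge c\,|E(\delta)\cap W(u)|\qquad(|u|\ge2).
\end{equation}

\begin{prop}\label{law}
There is a universal $\beta\in(0,\infty)$ such that, for $g\in\CC(\Lambda,s)$, $|u|\ge n_0$ and $s\le\delta\le\ell(u)$,
\[ |E(\delta)\cap W(u)|\asymp|W(u)|\,\bigl(\delta/\ell(u)\bigr)^{2\beta}.\]
\end{prop}

\subsection{Approximation by analytic maps}

\begin{lem}\label{shadow}
Let $g\in\CC(\Lambda,s)$ have irrational rotation number, and let $e=\ell_n+s/\ell_n$ be small. There are an analytic cubic critical circle map $F$, in a $C^\omega$-compact set depending only on $\Lambda$, and a smooth critical commuting pair $\hat\zeta$ with negative Schwarzian, such that:
\begin{itemize}
\item both have rotation number $[k_{n+1},k_{n+2},\dots]$;
\item the pairs $\RR^j\hat\zeta$, $j\ge0$, are uniformly controlled;
\item $d(\hat\zeta,\zeta_n(g))\le Ce^\theta$, and $d(\RR^j\hat\zeta,\zeta_j(F))\le C\lambda^j$ for $j\ge1$.
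\end{itemize}
\end{lem}

\begin{proof}
The sign $\approx$ will mean a difference $O(e^\theta)$. After rescaling, all neighborhoods below have uniform size.

{\em Step 1: analytic branches.} For $i<q_n$ let $z_i$ be the integer nearest to $B_i$. Let $h_i:B_i\to B_{i+1}$ be the map $(x-z_i)^3$ followed by the M\"obius map which makes $h_i$ agree with $g$ at the endpoints and the midpoint of $B_i$. By (\ref{c2}), the Schwarzian of $h_i\circ g^{-1}$ on $B_{i+1}$ is $O(\epsilon_i|B_{i+1}|^{-2})$, where $\epsilon_i=\omega(r_i)|B_i|^2/r_i^2$. Summing (\ref{sq}) over dyadic $r$ gives
\[ \sum\epsilon_i\le C(\ell_n^\theta+s/\ell_n)\approx0 .\]
The map $h_i\circ g^{-1}$ fixes three well separated points, including both endpoints. So it moves points by $O(\epsilon_i)$ in the hyperbolic metric of $B_{i+1}$. Each $h_i^{-1}$ contracts hyperbolic metrics, since $Sh_i<0$. Put $\psi=h_{q_n-1}\circ\dots\circ h_1$. By induction, $\psi^{-1}$ and $G_1^{-1}$ differ by $O(\sum\epsilon_i)$ in the hyperbolic metric of $B_1$.

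Each $h_i^{-1}$ maps the plane slit along $\R\setminus B_{i+1}$ univalently into the plane slit along $\R\setminus B_i$. So Koebe's theorem applies to $\psi^{-1}$. Let $\eta^*$ be the map $\psi(g(0)+\kappa x^3)$, written in the coordinate of $\zeta_n(g)=(\eta,\xi)$. It is holomorphic and bounded on a complex neighborhood of the domain of $\eta$. On the real line,
\[ \eta^*\approx\eta,\qquad D\eta^*\asymp x^2,\qquad S\eta^*\le-4/x^2 .\]
The same construction at level $n-1$ gives $\xi^*$.

{\em Step 2: a circle map.} Let $b=\xi^*(-1)\ge c$. Take a thin symmetric region along $[-1,b]$, bounded at its ends by a short vertical segment through $-1$ and by the image of this segment under $\xi^*$. Glue the ends by $\xi^*$ and uniformize the resulting annulus. We obtain a real univalent map $H$ on a neighborhood of $[-1,b]$, with $H(0)=0$ and $H\xi^*=H+1$ near $-1$. By Koebe's theorem, $H$ and $H^{-1}$ obey uniform bounds. Define
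\[ F^*(y)=\begin{cases}H\eta^*H^{-1}(y)&\text{near }[0,H(b)],\\ H\eta^*\xi^*H^{-1}(y-1)&\text{near }[H(b),1].\end{cases}\]
The two formulas agree near $H(b)$. Since $\eta$ and $\xi$ commute, the function $\Delta(y)=F^*(y+1)-F^*(y)-1$ is $\approx0$ on a real neighborhood of $0$. By the two-constants theorem it is $\approx0$ on a disc $|y|\le2h$. The Cauchy integral
\[ \chi(y)=\frac1{2i}\int_{-ih}^{ih}\Delta(z)\cot\pi(z-y)\,dz,\qquad 0<\operatorname{Re}y<1,\]
continues to a neighborhood of $[0,1]$. There it is real on $\R$, is $\approx0$, and satisfies $\chi(y+1)-\chi(y)=\Delta(y)$. Put
\[ F_1=F^*-\chi+a_0+a_1\sin2\pi y+a_2\cos2\pi y .\]
This map extends to a strip and commutes with $y\mapsto y+1$. Choose $a_1,a_2\approx0$ so that $DF_1(0)=D^2F_1(0)=0$. Then $DF_1\asymp\dist(y,\Z)^2$ on $\R$.

Let $\alpha=[k_{n+1},k_{n+2},\dots]$. The return map of $(\eta,\xi)$ to $[-1,\xi(-1)]$ is $\eta$ to the right of $0$ and $\eta\xi$ to the left. Transport it to $\R/\Z$ by $H$ multiplied by a constant $\approx1$. The result is a homeomorphism with rotation number $-\alpha$ whose lift is $\approx F_1-a_0$. By monotonicity of the rotation number, some $a_0\approx0$ gives $\rho(F_1)=-\alpha$. Put $F(y)=-F_1(-y)$. These maps lie in a compact set contained in some $\CC(\Lambda',0)$.

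{\em Step 3: back to pairs.} Let $\hat\eta$ equal $H^{-1}F_1H$ near $[0,b]$ and $\eta^*$ near $\xi(0)$, with a fixed cutoff in between. Near $[-1,0]$ put
\[ \hat\xi=\hat\eta^{-1}\circ H^{-1}\circ(F_1+1)\circ H .\]
The inverse of $\hat\eta$ is used only away from its critical value. Near $-1$ we get $\hat\xi=\xi^*$. Hence $\hat\xi\hat\eta=H^{-1}(F_1+1)H=\hat\eta\hat\xi$ near $0$, and $\hat\zeta=(\hat\eta,\hat\xi)$ is a commuting pair.

Its branches are $\approx\eta^*,\xi^*$ in $C^3$, and their derivatives have a double zero at $0$. So $x^2S\hat\eta\approx x^2S\eta^*\le-4$, and likewise for $\hat\xi$. Interpolation between $C^0$ and $C^3$ gives $d(\hat\zeta,\zeta_n(g))\approx0$.

By construction, $-H$ conjugates $\RR^j\hat\zeta$ to $\zeta_j(F)$ for $j\ge1$, before rescaling. Fact \ref{geo} for $F$ now gives control of all $\RR^j\hat\zeta$. This includes $j=0$, since $\hat\eta^k\hat\xi(0)$ and $\hat\eta^{k+1}\hat\xi(0)$ can be read off from $\RR\hat\zeta$. The conjugacy acts on an interval of length $O(\lambda^j)$, so after rescaling it is within $C\lambda^j$ of the identity in $C^3$. This proves the last claim.
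\end{proof}

\subsection{Saddle-node estimates}

The coefficients of (\ref{rec}) must be compared uniformly in the period.

\begin{lem}\label{funnel}
Let $\zeta,\tilde\zeta$ be pairs of the same period $k$ which satisfy all of Fact \ref{geo}(c). Suppose that $d(\zeta,\tilde\zeta)$ and $d(\RR\zeta,\RR\tilde\zeta)$ are at most $\delta$. For $x\in[-1,0]$ put $x_j=\eta^j\xi(x)$ and $\tilde x_j=\tilde\eta^j\tilde\xi(x)$. Then, for $0\le j\le k$,
\[ |x_j-\tilde x_j|+\bigl|\log D\eta^{k-j}(x_j)-\log D\tilde\eta^{k-j}(\tilde x_j)\bigr|\le C\delta^\theta .\]
\end{lem}

\begin{proof}
Write $d_j=x_j-x_{j+1}$ and $j^*=\min(j+1,k-j)$. For $j\le l<k$,
\begin{equation}\label{tel}
\log D\eta^{l-j}(x_j)=\log\frac{d_l}{d_j}+\sum_{i=j}^{l-1}\log\frac{D\eta(x_i)\,d_i}{d_{i+1}},
\end{equation}
and the $i$-th summand is $O(d_i)$. By Yoccoz's estimate, the left side of the claim is always bounded. So assume that $m=\lfloor\delta^{-1/13}\rfloor$ is large. We prove the bound $C/m$.

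{\em The two ends.} The errors $e_j=|x_j-\tilde x_j|$ satisfy $e_0,e_k\le C\delta$ and
\[ e_{j+1}=(D\eta(x_j)+O(e_j))e_j+O(\delta).\]
By (\ref{tel}), products of derivatives within $m^2+1$ steps of either end lie between $cm^{-4}$ and $Cm^4$. Induction forward from $0$ and backward from $k$ gives $e_j\le Cm^6\delta$ in these ranges. The quadratic terms are harmless because $m^8\delta$ is small. Consequently $|\log(d_j/\tilde d_j)|\le Cm^{10}\delta\le Cm^{-3}$ for $j^*\le m^2$.

Also $\sum_{i^*>m}d_i=O(1/m)$. It follows that $e_j=O(1/m)$ for all $j$, and that the sums in (\ref{tel}) for the two pairs differ by $O(1/m)$. It remains to compare $d_j$ with $\tilde d_j$ when $j^*>m^2$.

{\em The middle.} Now $k>m^2$. Let $x-\eta(x)$ attain its minimum $\mu$ on $[x_{k-1},x_0]$ at $x_*$, and put $y=x-x_*$, $b=-D^2\eta(x_*)/2$. By Yoccoz's estimate, $\mu\asymp k^{-2}$, and $x_*$ lies in $Z=[x_{k-m},x_m]$ at distance $\asymp1/m$ from both ends. Taylor's formula at $x_m$ gives $b\asymp1$.

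Write $\sim$ for equality up to a factor $1+O(1/m)$. On $Z$ we have $x-\eta(x)\sim\mu+by^2$ and $D\eta\sim1$. So the integral of $dy/(\mu+by^2)$ over each step inside $Z$ is $\sim1$. Its integral over $\R\setminus Z$ is $O(m)$. Put $x_j-x_*=\sqrt{\mu/b}\,\cot\varphi$ with $0<\varphi<\pi$. Integrating to the right and to the left of $x_j$, we get
\[ \varphi\sim j\sqrt{\mu b},\qquad \pi-\varphi\sim(k-j)\sqrt{\mu b}.\]
Therefore $\sqrt{\mu b}\sim\pi/k$ and
\[ d_j\sim\frac{\mu}{\sin^2\varphi}\sim\frac{\pi^2}{b\,k^2\sin^2(\pi j/k)} .\]
Since $|x_*-\tilde x_*|=O(1/m)$, we have $b\sim\tilde b$. Hence $d_j\sim\tilde d_j$.
\end{proof}

\subsection{Comparison of two families}

Fix the reference map $\tilde g(x)=x-\frac1{2\pi}\sin2\pi x$, and a word $\tilde u$ whose length is the number $n_0$ for $\tilde g$. Tildes mark objects associated with $\tilde g$. For a word $v$, possibly empty, put
\[ \mu(v)=\frac{|\tilde W(\tilde uv)|}{|\tilde W(\tilde u)|},\qquad \nu(v)=\frac{\tilde\ell(\tilde uv)}{\tilde\ell(\tilde u)} .\]

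\begin{lem}\label{comp}
Let $g\in\CC(\Lambda,s)$, $|u|\ge n_0$ and $s\le C\ell(uv)$. Then
\[ \ell(uv)\asymp\nu(v)\,\ell(u),\qquad |W(uv)|\asymp\mu(v)\,|W(u)| .\]
\end{lem}

\begin{proof}
Add constants to $g$ and $\tilde g$ so that their continued fractions are $uv11\dots$ and $\tilde uv11\dots$. Put $n=|u|$, $\tilde n=|\tilde u|$ and $N=|v|$. We first show that
\begin{equation}\label{dj}
\delta_j:=d(\zeta_{n+j}(g),\zeta_{\tilde n+j}(\tilde g))\le C\lambda^{\min(j,N-j)},\qquad0\le j\le N .
\end{equation}
We may assume that $m=\min(j,N-j)$ is large. For $1\le i\le m/2$, apply Lemma \ref{shadow} at the levels $n+j-i$ and $\tilde n+j-i$. In both cases $e\le C(\lambda^{j/2}+\lambda^{N-j})\le C\lambda^{m/2}$. Renormalize $i$ times. Use Fact \ref{key} to compare each pair with its approximation, and Fact \ref{conv} to compare the two analytic maps. This yields
\[ \delta_j\le CL^i\lambda^{\theta m/2}+C\lambda^i,\]
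provided the first term is below $\delta_0$. Taking for $i$ a small fixed fraction of $m$ proves (\ref{dj}).

In particular $\sum\delta_j^\theta\le C$. The ratios $\ell_{n+j-1}/\ell_{n+j}$ for the two maps agree up to factors $e^{O(\delta_j)}$. This gives the first claim.

For the second, parametrize the domains of $u_{n+j}$ and $\tilde u_{\tilde n+j}$ linearly by $[0,1]$. Let $M_j$ be the supremum of $u_{n+l}/\tilde u_{\tilde n+l}$ over $[0,1]$ and $l\in\{j-1,j\}$. By (\ref{rec}), (\ref{tel}) and $u_{n-1}\le C\min u_n$, we have $u_{n+1}\asymp k_{n+1}^3u_n(0)$. Hence $M_1\asymp u_n(0)/\tilde u_{\tilde n}(0)$.

Now compare the two recursions (\ref{rec}) term by term. All terms are positive. Lemma \ref{funnel} compares the coefficients and the points of evaluation, and (\ref{un}) bounds the effect of moving those points. Thus
\[ M_{j+1}\le M_j\exp\bigl(C(\delta_{j-1}+\delta_j+\delta_{j+1})^\theta\bigr),\qquad 1\le j<N .\]
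The same holds with the two maps exchanged. So
\[ u_{n+N}(0)/u_n(0)\asymp\tilde u_{\tilde n+N}(0)/\tilde u_{\tilde n}(0).\]
By (\ref{un}) and Proposition \ref{win}, a window of level $l$ has length $\asymp\ell_l/u_l(0)$. The second claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{law}}

Let $\mathcal V(\delta)$ be the set of minimal words with $\nu(v)\le\delta$, and put
\[ Z(\delta)=\sum_{v\in\mathcal V(\delta)}\mu(v).\]
This is the relative measure of $\tilde E(\delta\tilde\ell(\tilde u))$ in $\tilde W(\tilde u)$. It is non-decreasing, equals $1$ for $\delta\ge1$, and satisfies $Z(\delta/2)\ge cZ(\delta)$ by (\ref{dbl}).

Let $s\le\delta<\ell(u)$, and consider the words $v$ with $uv\in\mathcal W(\delta)$. Every infinite sequence has exactly one prefix among them. By Lemma \ref{comp}, they all have $\nu(v)\asymp\delta'$, where $\delta'=\delta/\ell(u)$. So the union of their reference windows lies between the unions for $\mathcal V(c\delta')$ and $\mathcal V(C\delta')$. Using Lemma \ref{comp} again, we get
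\begin{equation}\label{EZ}
|E(\delta)\cap W(u)|\asymp|W(u)|\,Z(\delta/\ell(u)).
\end{equation}
This also holds, trivially, when $\delta\ge\ell(u)$.

Apply (\ref{EZ}) to $\tilde g$ itself, with $u=\tilde uv$ and $\delta=\delta_1\delta_2\tilde\ell(\tilde u)$, and sum over $v\in\mathcal V(\delta_1)$. The result is
\[ Z(\delta_1\delta_2)\asymp Z(\delta_1)Z(\delta_2),\qquad 0<\delta_1,\delta_2\le1 .\]
Thus $-\log Z(e^{-x})$ is monotone, and additive up to a bounded error. Such a function is within a bounded distance of $2\beta x$ for some finite $\beta\ge0$. So $Z(\delta)\asymp\delta^{2\beta}$.

As $\delta\to0$, the sets $\tilde E(\delta)$ decrease to the set of irrational parameters, which has measure zero \cite{S}. Hence $\beta>0$. Since $\beta$ was defined from $\tilde g$ alone, it is universal. \qed

\section{Quasiperiodic parameters}

Let $f=F_\eps$, and let $g$ and $U$ come from Proposition \ref{mod}, with $\gamma=1/2$ if $\eps>0$. Windows refer to $g$. Call a continuous degree one map $\phi$ {\em admissible} if $\phi=g$ off $U+\Z$ and $\phi(U)\subset g(U)$. The maps $f$ and $f^\pm$ are admissible. The first two subsections apply to both signs of $\eps$.

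\subsection{The estimate from above}

\begin{lem}\label{lock}
There is $M_0$ with the following property. If $\eps$ is small, $0\le\rho(g_t)\le1$ and $t\notin E(M_0s)$, then $f_t$ is locked. Moreover, for every admissible $\phi$, the map $\phi_t$ has a cycle with rotation number $\rho(g_t)$.
\end{lem}

\begin{proof}
Irrational parameters belong to every $E(\delta)$, so $\rho(g_t)=p/q$. Put $h=g_t^q-p$.

Suppose first that $h(U)\cap U=\emptyset$. Then the cycles of $g_t$ miss $U$, and they are cycles of $\phi_t$. The interval $U$ lies in a gap of the periodic set, on which $h$ moves points in one direction. So $U$ never returns to itself under $g_t$. Each orbit of $f_t$ therefore visits $U$ at most once, and is eventually an orbit of $g_t$. Both claims follow.

Suppose now that $x$ and $h(x)$ lie in $U$. If $q>1$, write $p/q=[k_1,\dots,k_n]$ with $k_n\ge2$, and let $w=(k_1,\dots,k_n)$. Either $n=1$ or $t\in W(k_1,\dots,k_{n-1})$. In both cases $\ell(w)\ge cM_0s$. Apply Proposition \ref{move} with base map $g_{t_0}$, for an irrational $t_0\in W(w)$. For large $M_0$, the interval $2U$ lies well inside $A$ and $B$, and misses $B_i+\Z$ for $i<q$.

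At points of $2U$ which $h$ maps into $B$, we get $Dh\le Cs^2/\ell(w)^2\le1/4$. Moving continuously from $x$, we conclude that $h(2U)\subset2U$. We also get $g_t^i(2U)\subset B_i$, and $Dg_t^{q-1}\le C/\ell(w)^2$ on $g_t(2U)$. Hence on $2U$
\[ \phi_t^q-p=g_t^{q-1}\circ\phi_t-p .\]
This map sends $2U$ into itself, and is a contraction if $\phi=f$. For $q=1$ the same conclusion is immediate. Orbits of $f_t$ which enter $U$ converge to the resulting cycle, and the others are orbits of $g_t$.
\end{proof}

Sum Proposition \ref{law} over all $u$ of length $n_0$, for which $\ell(u)\asymp1$. This gives $|E(M_0s)|\le Cs^{2\beta}\le C|\eps|^\beta$. The dynamics is periodic in $t$, so the upper bounds of Theorems A and B are proved.

\subsection{Windows at the crossover scale}

After an integer shift of $T$, fix a word $u$ with $|u|\ge n_0$ whose closed cylinder is interior to $\{\rho(F_0+t):t\in T\}$. As $\eps\to0$, the map $g$ converges to $F_0$. So $W(u)\subset T$ and $|W(u)|\ge c$. For a fixed $M\ge1$, Proposition \ref{law} gives
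\begin{equation}\label{low}
|E(Ms)\cap W(u)|\ge c|\eps|^\beta .
\end{equation}
To obtain a lower bound, it thus suffices to find the desired behavior on a definite part of each $W(w)$ with $w\in\mathcal W(Ms)$.

\begin{lem}\label{cross}
There are $M$ and $j$ such that, for small $\eps$ and each $w\in\mathcal W(Ms)$, the following holds. Put $n=|w|$, $W=W(w)$, and let $J$ be the closure of $W(w1^j)$.

{\rm(a)} The $c|W|$-neighborhood of $J$ lies in $W$. If $\phi$ is admissible and non-decreasing, then $t\mapsto\rho(\phi_t)$ maps $J$ onto the closed cylinder of $w1^j$.

{\rm(b)} There are intervals $A^\pm\supset U$ of length $\asymp s$ such that, for $t\in J$ and admissible $\phi$, the maps $\eta_t=\phi_t^{[n]}|A^+$ and $\xi_t=\phi_t^{[n-1]}|A^-$ have the form $\psi\circ\phi_t$, with $D\psi\asymp s^{-2}$ and $|S\psi|\le Cs^{-6}$. Also
\[ \partial_t\eta_t\asymp s/|W|,\qquad 0<\partial_t\xi_t\le Cs/|W| .\]
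The intermediate images of $A^\pm$ have lengths $O(s^\theta)$.

{\rm(c)} For $x\in U$, the interval from $x$ to $\xi_t(x)$ has length at least $s$, and its $cs$-neighborhood lies in $A^+$. The same holds for $\eta_t(x)$ and $A^-$.
\end{lem}

\begin{proof}
Take as base parameter the point $t_0$ with continued fraction $w11\dots$. Let $A^+$ and $A^-$ be the $c_1\ell_n$-neighborhoods of $I_{n-1}$ and $I_n$. Choose $c_1$, then $c_2$, so small that for $|t-t_0|\le c_2|W|$ Proposition \ref{move} applies on $A^+$ at level $n$ and on $A^-$ at level $n-1$, with displacements below $c_1\ell_n/4$. The windows $W(w,2)$ and $W(w,1,2)$ lie on opposite sides of $t_0$ and have length $\asymp|W|$. So we may assume that all these $t$ belong to $W$. Choose $j$ so that $|J|\le c_2|W|/2$. None of these choices depends on $M$.

Now take $M$ large. Then $U$ is tiny compared with $c_1\ell_n$, and the intermediate images avoid it. So $\eta_t=\psi\circ\phi_t$ with $\psi=g_t^{q_n-1}-p_n$, and similarly for $\xi_t$. Proposition \ref{move} gives (c) and the bounds on first derivatives. The bounds on $S\psi$ and on the intermediate images follow from the chain rule and (\ref{sq}).

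A window containing an endpoint of $J$ belongs to a prefix of $w1^j$, and $\ell(w1^j)>M_0s$ for large $M$. So Lemma \ref{lock} applies at both endpoints, which proves (a).
\end{proof}

We shall use the identity
\begin{equation}\label{hill}
v''=-\tfrac12\,S\psi\cdot v,\qquad v=(D\psi)^{-1/2}.
\end{equation}
It shows that a rescaled diffeomorphism with bounded distortion and bounded Schwarzian is bounded in $C^3$.

\subsection{The estimate from below}

Let $\eps<0$, and apply Lemma \ref{cross} to $\phi=f$. Since $Df\asymp s^2$ on $A^\pm$, the maps $\eta_t$ and $\xi_t$, rescaled by $s$, are bounded in $C^3$ and have derivatives $\asymp1$. For $t\in J$ put
\[ \alpha(t)=\frac{|q_n\rho(f_t)-p_n|}{|q_{n-1}\rho(f_t)-p_{n-1}|}.\]
This function maps $J$ onto the closed cylinder of $1^j$. Fix a subset $\mathcal D$ of that cylinder, of positive measure, whose elements satisfy the Diophantine condition of Fact \ref{HY} with a common constant.

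Suppose that $\alpha(t)\in\mathcal D$. Glue the ends of $[\eta_t(0),\xi_t\eta_t(0)]$ by $\xi_t$, using a chart which is $C^3$-bounded together with its inverse. The return map becomes a circle diffeomorphism with rotation number $-\alpha(t)$, to which Fact \ref{HY} applies uniformly. Extend its linearizing coordinate by the dynamics to a neighborhood of $[\eta_t(0),\xi_t(0)]$. We get a coordinate with derivative $\asymp1/s$, in which $\xi_t$ and $\eta_t$ are the translations by $1$ and $-\alpha(t)$.

For $t'$ close to $t$, the maps $\xi_{t'}$ and $\eta_{t'}$ differ from these translations by at most $C|t'-t|/|W|$. Follow an orbit of their return map through $N_\xi$ steps of the first kind and $N_\eta$ steps of the second. The orbit stays bounded, so
\[ |N_\xi-\alpha(t)N_\eta|\le C+C(N_\xi+N_\eta)\,|t'-t|/|W| .\]
Since $N_\xi/N_\eta\to\alpha(t')$, we obtain $|\alpha(t')-\alpha(t)|\le C|t'-t|/|W|$.

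Thus the upper derivative of $\alpha$ is at most $C/|W|$ in absolute value at every point of $\alpha^{-1}(\mathcal D)$. It follows that $|\alpha^{-1}(\mathcal D)|\ge c|\mathcal D||W|$. Together with (\ref{low}), this completes the proof of Theorem A.

\section{Chaotic parameters}

From now on $\eps>0$.

\subsection{Non-trivial rotation intervals}

Let $t\in E(cs)$, with $c$ small. By Proposition \ref{win}(a), there is an odd $l$ such that $\rho(g_t)<p_l/q_l$ and $z=g_t^{[l]}(0)\in(-s/2,0)$. We have $f^+(z)=f^+(0)$ and $f^+\ge g$. Therefore $(f_t^+)^{[l]}(z)\ge z$, and
\[ \rho(f_t^+)\ge p_l/q_l>\rho(g_t)\ge\rho(f_t^-).\]
By (\ref{dbl}) and (\ref{low}), $|E(cs)\cap T|\ge c\eps^\beta$. This settles properties 1, 2 and 3 of Theorem B.

\subsection{Absolutely continuous measures}

Fix $w\in\mathcal W(Ms)$ and keep the notation of Lemma \ref{cross}. We shall find inside $W$ a copy of the quadratic family of definite relative size. The construction involves a small $\gamma$ and a large $m$. Constants do not depend on them unless this is indicated, and $\eps$ is taken small after both are fixed. Convergents are those of $w11\dots$.

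\paragraph{A periodic turning point.}
Let $m\ge j+2$ and $P/Q=p_{n+m}/q_{n+m}$. By Lemma \ref{cross}(a), some $t\in J$ satisfies $(f_t^-)^Q(c_+)=c_++P$. Put $x_i=(f_t^-)^i(c_+)$. For $0<i<Q$ the point $x_i$ avoids the plateau $[e_-,c_+]$ mod $1$, since otherwise the period would be smaller. So $(x_i)$ is also an orbit of $f_t$.

Consider the returns of this orbit to the interval between $\eta_t(c_+)$ and $\xi_t(c_+)$. Up to time $q_{n+l}$ there are at most $C2^l$ of them. Each is given by $\eta_t$ or $\xi_t$, applied at distance at least $cs$ from the boundary of its domain.

\begin{lem}\label{near}
For every $\gamma\in(0,1)$ there is $m(\gamma)$ such that, if $m>m(\gamma)$, then $x_{Q-i}\in(c_+,(1+\gamma)s)$ mod $1$ for some $1\le i\le q_{n+m(\gamma)}$.
\end{lem}

\begin{proof}
Let $\bar g$ be the map of Proposition \ref{mod} for this $\gamma$. Bars mark its windows and scales. Put $l=n+m(\gamma)$. If the claim fails, then $x_{Q-q_l},\dots,x_Q$ is an orbit of $\bar g_t$. The order of these points forces $\rho(\bar g_t)$ to lie between $p_l/q_l$ and $p_{l-1}/q_{l-1}$. So $t\in\bar W(w')$, where $w'=w1^{m(\gamma)-3}$.

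The map $\bar g$ is admissible. By Lemma \ref{cross}, it has an irrational parameter $t'\in J$ with $|\bar g_{t'}^{[n]}(0)|\le Cs$. Proposition \ref{win}(a) then gives $\bar\ell(w')\le C(\gamma)\lambda(\gamma)^{m(\gamma)}s$. For large $m(\gamma)$, the interval between $\bar g_t^{[l-3]}(0)$ and $\bar g_t^{[l-4]}(0)$ thus lies in $(-s/2,s/2)$. Every orbit of $\bar g_t$ meets it within $q_{l-3}$ steps. This is impossible, because our orbit avoids the plateau.
\end{proof}

\paragraph{Koebe space.}
Put $N=q_{n+m(1/2)}$, and assume $m>m(1/2)$.

\begin{lem}\label{space}
There is $\delta\in(0,1)$, independent of $m$, such that $f_t^{Q-1}-P$ maps a neighborhood of $x_1$ diffeomorphically onto $\hat V=(c_+-\delta s,c_++\delta s)$.
\end{lem}

\begin{proof}
We work mod $1$. Take the maximal interval around $x_1$ on which $f_t^{Q-1}$ has no critical points, and split it at $x_1$. Some image of the left half is $[c_+,x_i]$, with $0<i<Q$. So the final image of this half is $[x_{Q-i},c_+]$, which contains the plateau.

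Some image of the right half is $[x_i,c_-]$, which contains $[e_-,c_-]$. Since $f(e_-)=f(c_+)$, the final image contains $[c_+,x_{Q-i}]$. The intervals $(e_-,c_-)$ and $(c_+,e_+)$ have the same image under $f$. So by Lemma \ref{near} with $\gamma=1/2$, a point of $(e_-,c_-)$ reaches $c_+$ within $N$ steps. Hence $Q-i\le N$.

It remains to show that $x_l\notin(c_+,c_++\delta s)$ for $1\le l\le N$. Otherwise $l$ is a return time. On $I=[c_+,c_++2\delta s]$, the map $(f_t^-)^l$ is then a composition of a bounded number of the maps $\eta_t,\xi_t$. These are uniformly Lipschitz, and the first one has derivative $O(\delta)$ on $I$. For small $\delta$ the composition maps $I$ into itself. So $f_t^-$ has a cycle of period at most $l<Q$, a contradiction.
\end{proof}

\paragraph{Distortion.}
For $1\le i\le Q$ put $\Psi_i=f_t^{Q-i}-P$. Let $\hat V_i\supset V_i\ni x_i$ be the pullbacks under $\Psi_i$ of $\hat V$ and of its middle half.

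By Lemma \ref{cross}(c), $\hat V_i$ lies in the arc between $x_{i+q_n}-p_n$ and $x_{i+q_{n-1}}-p_{n-1}$. These arcs overlap with multiplicity at most $C(m)$. Each is covered by a bounded number of atoms of the partition by $x_0,\dots,x_{q_n+q_{n-1}-1}$. The atoms have length $O(s^\theta)$ by Lemma \ref{cross}(b). So $\sum|\hat V_i|^2\le C(m)s^\theta\le1$.

Let $d(x)$ be the distance from $x$ to the turning points. Near $0$, formula (\ref{nf}) gives $D^3f\,Df-\frac32(D^2f)^2\asymp-(x^2+s^2)$ and $|Df|\asymp(|x|+s)\,d(x)$. Therefore, on the whole circle,
\[ -C/d^2\le Sf\le C-c/d^2 .\]
By the Koebe principle, $\Psi_i$ has bounded distortion on $V_i$, and $d\asymp d(x_i)$ on $V_i$ for $i<Q$. Put $\Theta=\sum_{i<Q}|V_i|^2/d(x_i)^2$. The chain rule gives $|V_1|^2S\Psi_1\le C-c\Theta$ throughout $V_1$. By (\ref{hill}) and bounded distortion, $\Theta\le C$. Hence $|V_i|^2|S\Psi_i|\le C$ for all $i$, and the maps $\Psi_i|V_i$ are uniformly $C^3$-bounded after rescaling.

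\paragraph{The quadratic family.}
Put $\Sigma=\sum_{i\le Q}1/|V_i|$ and $\Phi_i(y)=\Psi_i(\Psi_i^{-1}(y)+\tau)$. Near $c_+$,
\[ f_{t+\tau}^Q-P=\Phi_Q\circ\dots\circ\Phi_1\circ\Psi_1\circ f_t .\]
Use the variables $z=(x-c_+)/s$ and $\sigma=\tau\Sigma$. On a uniform neighborhood of the origin, $\Phi_i-\mathrm{id}$ has $C^2$ norm at most $C/(\Sigma|V_i|)$ as a function of $(z,\sigma)$. These bounds add up to $C$. So the composition $\Phi(z,\sigma)$ of the $\Phi_i$ is bounded in $C^2$. It satisfies $\Phi(z,0)=z$ and $b:=\partial_\sigma\Phi(0,0)\asymp1$.

In the same variable, $\Psi_1\circ f_t$ has the form $h(Lp(z))$. Here $h$ and $p$ are $C^3$-bounded near $0$, and
\[ h(v)=v+O(v^2),\qquad p(z)=z^2+O(z^3),\qquad L\asymp s^3/|V_1| .\]
Put $X=Lz$ and $a=Lb\sigma$. For large $L$, the map $f_{t+\tau}^Q-P$ becomes
\begin{equation}\label{quad}
X\mapsto X^2+a+E(X,a),\qquad \|E\|_{C^2([-3,3]^2)}\le C/L .
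\end{equation}

Let $m>m(\gamma)$. The image under $f_t$ of the point found in Lemma \ref{near} is a critical point of $\Psi_1$. It lies within $C\gamma^2s^3$ of $x_1$. By bounded distortion, $|V_1|\le C\gamma^2s^3$, and so $L\ge c/\gamma^2$.

On the other hand, $f_t^Q-P$ is a composition near $c_+$ of at most $C2^m$ maps $\eta_t,\xi_t$. The last of them is $\eta_t$, and their derivatives along the orbit are non-negative. Also $\partial_tf_t^Q(c_+)\asymp s\Sigma$. Lemma \ref{cross}(b) therefore gives
\[ L\le C(m),\qquad c/|W|\le\Sigma\le C(m)/|W| .\]

\paragraph{Conclusion.}
The range $|a|\le3$ corresponds to $|\tau|\le C\gamma^2|W|$. Fix $\gamma$ so small that these parameters lie in $W$ and that Fact \ref{jak} applies to (\ref{quad}). Then fix $m>\max(j+2,m(1/2),m(\gamma))$. We obtain a subset of $W$ of measure at least
\[ \frac{b_1}{Lb\Sigma}\ge c(m)\,|W| \]
on which the $Q$-th iterate has an absolutely continuous ergodic probability with positive Lyapunov exponent. Averaging its $Q$ images gives such a measure for the circle map itself. The number $m$ depends on neither $w$ nor $\eps$. By (\ref{low}), the lower bound for property 4 follows, and Theorem B is proved.

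\end{document}
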